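\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{remark}[dfn]{Remark}
\newtheorem{example}[dfn]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\title[Inverse problems for first-order hyperbolic systems]{Determination of time-dependent anisotropic media in first-order hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove global uniqueness for the principal coefficient of a first-order symmetric hyperbolic system, when this coefficient is a smooth function of both space and time and is constant outside a compact set. The data are the boundary values of the fastest plane waves, sent from an arbitrarily small open set of directions. In three-dimensional elasticity with given density, all 21 elastic moduli are determined, provided that the fastest speed is simple and the slowness surface contains no ellipsoid. The moduli need not be analytic or close to constants, and caustics are allowed. We also treat Maxwell's equations in biaxial media. In the absence of caustics, we obtain Lipschitz stability from finitely many directions.
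\end{abstract}
\maketitle

\section{Introduction}
Let $d\ge2$, let $\Omega\subset\R^d$ be a bounded domain with smooth boundary and outer unit normal $\nu$, and put $Q:=\Omega\times(0,T)$ with $T>0$. We write $y=(x,t)$. Given constant real symmetric $N\times N$ matrices $A^1,\dots,A^d$, we consider
\[Pu:=\partial_t\big(E(x,t)u\big)+\sum_{j=1}^dA^j\partial_{x_j}u.\]
The coefficient $E$, called the \emph{medium}, is a smooth function on $\R^{d+1}$ with values in the real symmetric positive definite matrices. It equals a known constant matrix $E_0$ outside a compact subset of $Q$. The equations of elasticity and of electromagnetism have this form, and $E$ then contains the material parameters. We study the determination of $E$, as a function of all $d+1$ variables, from waves observed on $\partial\Omega$.

\subsubsection*{State of the art}
For scalar first-order equations, the method of Bukhgeim and Klibanov \cite{BK}, which rests on Carleman estimates, gives stability for inverse source and coefficient problems (e.g., \cite{CFGY}, \cite{CFY}, and \cite{GY}). Floridia and Takase \cite{FT} allowed the known coefficients to vary in time, as long as the direction of the velocity stays fixed. They also determined time-independent principal coefficients. A Carleman estimate for symmetric systems is due to Floridia, Takase, and Yamamoto \cite{FTY}. The unknown coefficients in this line of work are functions of $x$ alone.

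Unknown coefficients depending on $(x,t)$ have been studied mainly for the scalar wave equation. We refer to Stefanov \cite{St} for potentials, to Eskin \cite{Es} for coefficients analytic in time, and to Alexakis, Feizmohammadi, and Oksanen \cite{AFO} for potentials on Lorentzian manifolds with a curvature bound. Following Rakesh and Salo \cite{RS}, Krishnan, Rakesh, and Senapati \cite{KRS} applied the Bukhgeim--Klibanov method on the fronts of delayed plane waves and recovered time-dependent lower-order coefficients. Recently, Oksanen, Rakesh, and Salo \cite{ORS} used this approach to determine a Lorentzian metric up to a diffeomorphism, when one of the two metrics is close to the Minkowski metric or satisfies related simplicity conditions. See also Filippas and Oksanen \cite{FO}.

For systems with several wave speeds much less is known, even for time-independent media. In elasticity there are results for isotropic media (\cite{Ra}, \cite{SUV}), transversely isotropic media \cite{dHUV}, and piecewise homogeneous media \cite{CNO}; anisotropic perturbations in elastic scattering are studied in \cite{LMOSZ}. De Hoop, Ilmavirta, Lassas, and V\'arilly-Alvarado \cite{dHILV} showed that a generic slowness surface is irreducible, so that a piece of one sheet determines the other sheets. For Maxwell's equations, Kurylev, Lassas, and Somersalo \cite{KLS} treated anisotropic media in which both polarizations have the same speed. We know of no earlier uniqueness theorem for a smooth, fully anisotropic, time-dependent elastic or birefringent medium.

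\subsubsection*{Purpose of this paper}
We prove such theorems, as cases of one result for the operator $P$. For elasticity our hypotheses are pointwise algebraic conditions on the stiffness tensor. Nothing is assumed about the size of its derivatives or about the geometry of its rays.

We take from \cite{KRS} and \cite{ORS} the idea of using plane waves with all delays, together with a timelike weight behind the front, and from \cite{dHILV} the idea of exploiting irreducibility. Three further points make the argument work for systems and for large perturbations. First, the jump relations on several fronts form an overdetermined elliptic system for the differences of the media, the phases, and the amplitudes. This system recovers the derivative lost in subtracting two equations with different principal parts, and the slow waves never have to be analyzed. Second, the argument is local near a latest point at which two media differ. At any given point, the first arrival from almost every direction is smooth, whatever caustics are present elsewhere. Third, in elasticity the required ellipticity follows from irreducibility and the symmetry of the stress.

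It is essential that the unknown perturbation has finite duration. Our theorems do not cover an unknown time-independent medium.

\subsubsection*{Structure of this paper}
Section \ref{Preliminary} states the uniqueness theorem (Theorem \ref{uniqueness}), the stability theorem (Theorem \ref{stability}), and the results for elasticity (Theorem \ref{elasticity}) and Maxwell's equations (Theorem \ref{Maxwell}). Section \ref{Estimates} contains the Carleman estimate, the elliptic estimate, and two lemmas on the direct problem. The theorems are proved in section \ref{Proof}, and the two lemmas in the Appendix.

\section{Preliminary and statements of main results}\label{Preliminary}
The dot denotes the bilinear product, also for complex vectors, and $d\varphi:=(\nabla_x\varphi,\partial_t\varphi)$. For a positive definite matrix $E$ and a covector $\xi=(\xi',\tau)$, set
\[A(\xi'):=\sum_{j=1}^d\xi'_jA^j,\quad L(E,\xi):=\tau E+A(\xi'),\quad H(E,\xi'):=\max_{a\in\R^N\setminus\{0\}}\frac{-a\cdot A(\xi')a}{a\cdot Ea}.\]
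For real $\xi$, we have $L(E,\xi)\ge0$ exactly when $\tau\ge H(E,\xi')$. We call $(E,\xi')$ \emph{simple} if $\xi'\ne0$ and the kernel of $L(E,(\xi',H(E,\xi')))$ is one-dimensional. The simple pairs form an open set, on which $H$ is smooth. The \emph{fastest sheet} is
\[\Sigma(E):=\{(\xi',H(E,\xi'))\mid (E,\xi')\text{ is simple}\}.\]

The \emph{rays} of a medium are the solutions $(X,\Xi)(t;z,\omega)$ of
\begin{equation}\label{ray}\dot X=-\nabla_{\xi'}H,\quad \dot\Xi=\nabla_xH,\quad (X,\Xi)|_{t=0}=(z,\omega),\end{equation}
where $H=H(E(x,t),\xi')$. We fix a nonempty open cone $\cO\subset\R^d\setminus\{0\}$ and will assume:
\begin{equation}\label{simple}\begin{gathered}\text{for all }z\in\R^d\text{ and }\omega\in\cO,\text{ the ray exists for }0\le t\le T,\\ \text{and }(E(X,t),\Xi)\text{ is simple along it.}\end{gathered}\end{equation}
This is automatic if $(E(y),\xi')$ is simple for all $y$ and all $\xi'\ne0$. Rays are allowed to focus and to cross.

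For $\omega\in\cO$, let $a_\omega$ be a unit vector in the kernel of $L(E_0,(\omega,H(E_0,\omega)))$. For a profile $\theta:\R\to\R$, let $u^{\omega,\theta}$ be the solution of
\begin{equation}\label{direct}\begin{cases}Pu=0&\text{in }\R^{d+1},\\ u=\theta\big(\omega\cdot x+H(E_0,\omega)t\big)a_\omega&\text{for }t\le0.\end{cases}\end{equation}
We denote by $U_\omega(\cdot,s)$ the $L^2_{\rm loc}$ solution with the step profile $\theta=\one_{(s,\infty)}$.

Let $\cV$ be a linear space of real symmetric $N\times N$ matrices. It describes which material parameters are unknown.

\begin{dfn}\label{nondegenerate}
A positive definite matrix $E$ is called $\cV$-nondegenerate if the following holds for every nonempty open set $\cU\subset\Sigma(E)$ and every nonzero $\zeta=(\zeta',\zeta_0)\in\R^d\times\mathbb C$. There are finitely many $\xi_j=(\xi_j',\tau_j)\in\cU$ such that, with $0\neq a_j\in\ker L(E,\xi_j)$, the equations
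\begin{equation}\label{symbol}\begin{cases}\tau_jFa_j+\lambda_jL(E,\zeta)a_j+L(E,\xi_j)\alpha_j=0,\\ \zeta_0Fa_j+L(E,\zeta)\alpha_j=0\end{cases}\quad\text{for all }j\end{equation}
have only the zero solution $F\in\cV+i\cV$, $\lambda_j\in\mathbb C$, $\alpha_j\in\mathbb C^N$.
\end{dfn}

Informally, a perturbation $Fe^{i\zeta\cdot y}$ of the medium must do more than modulate the phase and the amplitude of every fast wave. Theorems \ref{elasticity} and \ref{Maxwell} verify this condition in concrete terms.

\subsection{General systems}
A subscript $i=1,2$ refers to the medium $E_i$.

\begin{thm}\label{uniqueness}
Let $E_1$ and $E_2$ be media satisfying \eqref{simple}. Assume that $E_1(y)$ is $\cV$-nondegenerate and $E_1(y)-E_2(y)\in\cV$ for every $y\in Q$. If
\[u_1^{\omega,\theta}=u_2^{\omega,\theta}\quad\text{on }\partial\Omega\times(0,\infty)\]
for all $\omega\in\cO$ and $\theta\in C_c^\infty(\R)$, then $E_1=E_2$. It is enough that each difference $v=u_1^{\omega,\theta}-u_2^{\omega,\theta}$ satisfies
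\begin{equation}\label{flux}v\cdot A(\nu)v=0\quad\text{on }\partial\Omega\times(0,\infty).\end{equation}
\end{thm}

We call a medium \emph{caustic-free in the direction $\omega$} if \eqref{simple} holds for this $\omega$ and $\partial_zX(t;z,\omega)$ is invertible for all $z\in\R^d$ and $t\in[0,T]$. In this case $U_\omega$ vanishes for $s>\varphi_\omega(y)$ and has a nonzero jump at $s=\varphi_\omega(y)$, where $\varphi_\omega$ is smooth (Lemma \ref{arrival}). Hence $U_\omega|_{t=T}$ determines the arrival function $\varphi_\omega(\cdot,T)$ and the waveform
\[Y_\omega(x,r):=U_\omega\big(x,T,\varphi_\omega(x,T)-r\big),\quad r>0.\]
For a compact set $K\subset Q$ and a sequence $M=(M_k)_{k\ge0}$ of positive numbers, define
\[D(K,M):=\{\text{media }E\mid \supp(E-E_0)\subset K,\ \|E\|_{C^k}\le M_k\text{ for all }k\}.\]

\begin{thm}\label{stability}
Let $E_*\in D(K,M)$ be caustic-free in every direction of $\cO$, and let $E_*(y)$ be $\cV$-nondegenerate for every $y\in K$. Then there are $\omega_1,\dots,\omega_m\in\cO$ and $\epsilon,\ell,C>0$ such that
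\begin{align*}\|E_1-E_2\|_{H^1(Q)}\le C\sum_{j=1}^m\Big(&\|(\varphi_{1,\omega_j}-\varphi_{2,\omega_j})(\cdot,T)\|_{H^1(\R^d)}\\
&+\|Y_{1,\omega_j}-Y_{2,\omega_j}\|_{H^2(0,\ell;L^2(\R^d))}\Big)\end{align*}
whenever $E_1,E_2\in D(K,M)$, $\|E_i-E_*\|_{L^\infty}\le\epsilon$, and $E_1-E_2$ takes values in $\cV$.
\end{thm}

Here both the data and the unknown depend on $d+1$ variables, so the problem is formally determined.

\subsection{Anisotropic elasticity}
The velocity $v$ and the symmetric stress $S$ satisfy
\begin{equation}\label{elastic}\partial_t(\rho v)=\operatorname{div}S,\qquad \partial_t(\sC^{-1}S)=\tfrac12(\nabla v+\nabla v^T).\end{equation}
This is the first-order form of $\partial_t(\rho\,\partial_t\mathsf u)=\operatorname{div}(\sC\nabla\mathsf u)$. The density $\rho(x,t)>0$ is given. The stiffness tensor $\sC(x,t)$ is a symmetric positive definite operator on symmetric matrices, with 21 independent components when $d=3$. Thus $u=(v,S)$ and $E=\diag(\rho I,\sC^{-1})$. Let $\cV_{\rm el}$ be the space of all $\diag(0,G)$ with $G$ symmetric. The Christoffel matrix is $\Gamma(\xi')_{ik}:=\sum_{j,l}\sC_{ijkl}\xi'_j\xi'_l$. We use two conditions on a tensor:
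\begin{gather}\label{qP}\text{the largest eigenvalue of }\Gamma(\xi')\text{ is simple for every }\xi'\ne0;\\
\label{irreducible}\det\big(\rho\tau^2I-\Gamma(\xi')\big)\text{ is irreducible in }\R[\xi',\tau].\end{gather}

\begin{thm}\label{elasticity}
Condition \eqref{irreducible} implies that $\diag(\rho I,\sC^{-1})$ is $\cV_{\rm el}$-nondegenerate. Moreover, let $\diag(\rho I,\sC_i^{-1})$, $i=1,2$, be media such that, at every point, $\sC_1$ and $\sC_2$ satisfy \eqref{qP} and $\sC_1$ satisfies \eqref{irreducible}. Let $\cO$ be any nonempty open cone. If
\[v_1^{\omega,\theta}=v_2^{\omega,\theta}\quad\text{on }\partial\Omega\times(0,\infty)\]
for all $\omega\in\cO$ and $\theta\in C_c^\infty(\R)$, then $\sC_1=\sC_2$.
\end{thm}

\begin{remark}\label{ellipsoid}
For $d=2,3$, condition \eqref{irreducible} says that the slowness surface $\{\xi'\mid\det(\rho I-\Gamma(\xi'))=0\}$ contains no ellipse or ellipsoid, respectively. Indeed, a factor of odd degree would vanish at some real $(\xi',0)\ne0$, contrary to $\det\Gamma(\xi')>0$. A reducible determinant therefore has a quadratic factor. This factor has real roots in $\tau$ and is definite on $\tau=0$, so it defines an ellipsoid. Conversely, an ellipsoid in the surface gives a quadratic factor. In these dimensions \eqref{irreducible} holds on an open dense set of tensors \cite{dHILV}.
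\end{remark}

\begin{example}
Condition \eqref{irreducible} cannot be omitted. Let $d=3$, $\rho=1$, and let $\sC_0$ be constant and isotropic. For $0\neq\vartheta\in C_c^\infty(Q)$, define, with summation over repeated indices and the Levi-Civita symbol $\epsilon$,
\[(\widetilde\sC e)_{ij}:=\epsilon_{ikm}\epsilon_{jln}\,e_{kl}\,\partial_m\partial_n\vartheta.\]
This tensor has all the elastic symmetries, and $\operatorname{div}(\widetilde\sC\nabla^2w)=0$ for every scalar function $w$. The fastest plane waves of $\sC_0$ have displacements of the form $\nabla w$, so they also solve the equation for $\sC_0+\widetilde\sC$. For small $\vartheta$, these two different media satisfy \eqref{qP} and give the same data.
\end{example}

\begin{remark}
The known background may be inhomogeneous if data are given on all of $\partial Q$. Let $\rho,\sC_1,\sC_2$ be smooth and satisfy the pointwise hypotheses of Theorem \ref{elasticity} on a convex open neighborhood of $\overline Q$, with $\supp(\sC_1-\sC_2)$ a compact subset of $Q$. If the smooth solutions of the two systems in $\overline Q$ have the same set of traces on $\partial Q$, then $\sC_1=\sC_2$. To see this, extend $(\rho,\sC_1)$ by composing with a smooth map into that neighborhood which is the identity near $\overline Q$ and constant far away, and extend $\sC_2$ by $\sC_1$. Gluing solutions along $\partial Q$ shows that the solutions of \eqref{direct} agree outside $Q$. Theorem \ref{elasticity} then applies in a larger cylinder.
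\end{remark}

\subsection{Maxwell's equations}
Let $d=3$. In a nonmagnetic medium with permittivity matrix $\varepsilon(x,t)$, the electric and magnetic fields $u=(e,h)$ satisfy
\[\partial_t(\varepsilon e)=\operatorname{curl}h,\qquad\partial_th=-\operatorname{curl}e.\]
Here $E=\diag(\varepsilon,I)$, and $\cV_{\rm em}$ denotes the space of all $\diag(G,0)$ with $G$ symmetric. The matrix $\varepsilon$ is \emph{biaxial} if its three eigenvalues are distinct.

\begin{thm}\label{Maxwell}
If $\varepsilon$ is biaxial, then $\diag(\varepsilon,I)$ is $\cV_{\rm em}$-nondegenerate. Moreover, let $\diag(\varepsilon_i,I)$, $i=1,2$, be media satisfying \eqref{simple}, with $\varepsilon_1$ biaxial at every point. If $\nu\times e_1^{\omega,\theta}=\nu\times e_2^{\omega,\theta}$ on $\partial\Omega\times(0,\infty)$ for all $\omega\in\cO$ and $\theta\in C_c^\infty(\R)$, then $\varepsilon_1=\varepsilon_2$.
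\end{thm}

In this case \eqref{simple} means that $\Xi$ is never parallel to an optic axis. It holds, for instance, if $\varepsilon_i$ is $C^1$-close to a constant biaxial matrix and the directions in $\cO$ stay away from the two optic axes of that matrix.

\section{Carleman estimate and auxiliary estimates}\label{Estimates}
For a smooth real weight $\psi$ and $\sigma\ge1$, we use the norms
\[\|v\|_k:=\sum_{|\gamma|\le k}\sigma^{k-|\gamma|}\|e^{\sigma\psi}\partial_y^\gamma v\|_{L^2(\R^d\times(0,T))}.\]
Constants denoted by $C$ do not depend on $\sigma$.

\subsection{Carleman estimate}
The following estimate holds behind a fastest front and needs no information on the front itself.

\begin{prop}\label{Carleman}
Let $K'\subset\R^d\times[0,T]$ be compact. Let $\varphi$ and $\psi$ be smooth near $K'$, with $L(E,d\varphi)\ge0$ and $L(E,d\psi)>0$ on $K'$. Then there are $C,\sigma_*>0$ such that
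\begin{align*}\sigma^2\int_{\{\varphi>s\}}e^{2\sigma\psi}|v|^2dy\le{}& C\int_{\{\varphi>s\}}e^{2\sigma\psi}|Pv|^2dy\\
&+C\sigma\int_{\{\varphi(\cdot,T)>s\}}e^{2\sigma\psi(x,T)}|v(x,T)|^2dx\end{align*}
for all $\sigma\ge\sigma_*$, $s\in\R$, and $v\in C^1(\R^d\times[0,T];\R^N)$ supported in $K'$.
\end{prop}

\begin{proof}
For a smooth function $n=n(\varphi)$, the symmetry of $E$ and $A^j$ gives
\begin{align}\label{identity}&\partial_t\big(ne^{2\sigma\psi}v\cdot Ev\big)+\sum_j\partial_{x_j}\big(ne^{2\sigma\psi}v\cdot A^jv\big)\\
&=e^{2\sigma\psi}\Big(2\sigma n\,v\cdot L(E,d\psi)v+n'\,v\cdot L(E,d\varphi)v+n\,v\cdot\big(2Pv-(\partial_tE)v\big)\Big).\notag\end{align}
Take $n\ge0$ nondecreasing and integrate over $\R^d\times(0,T)$. The term with $n'$ and the boundary term at $t=0$ have favorable signs and can be dropped. For large $\sigma$, the Cauchy--Schwarz inequality gives the estimate with $n(\varphi)$ in place of $\one_{\{\varphi>s\}}$, with constants independent of $n$. Let $n$ increase to $\one_{(s,\infty)}$.
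\end{proof}

The same computation with $n=1$ applies to a scalar operator $\partial_t+V(y)\cdot\nabla$ with smooth real $V$ and $\partial_t\psi+V\cdot\nabla\psi>0$; compare \cite[Proposition 3.1]{FT}. Applying it to $\sigma v$ and to the first derivatives of $v$, we obtain for large $\sigma$
\begin{equation}\label{scalar}\sigma\|v\|_1\le C\|(\partial_t+V\cdot\nabla)v\|_1+Ce^{C\sigma}\|(v,dv)(\cdot,T)\|_{L^2(\R^d)}.\end{equation}

\subsection{Elliptic estimate}
Given smooth coefficients $E(y)$, $\xi_j(y)$, $\tau_j(y)$, and $a_j(y)$, define for a $\cV$-valued function $F$, scalar functions $\phi_j$, and vector-valued functions $\alpha_j$
\begin{align}\label{operators}\begin{split}\mathcal R_j&:=\tau_jFa_j+L(E,d\phi_j)a_j+L(E,\xi_j)\alpha_j,\\
\mathcal T_j&:=(\partial_tF)a_j+E\partial_t\alpha_j+A(\nabla)\alpha_j.\end{split}\end{align}
Here $\tau_j(y)$ need not be the last component of $\xi_j(y)$.

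\begin{prop}\label{elliptic}
Let $\bar E$ be $\cV$-nondegenerate and let $\cU\subset\Sigma(\bar E)$ be nonempty and open. There are $\bar\xi_j=(\bar\xi_j',\bar\tau_j)\in\cU$, $1\le j\le m$, such that for any nonzero $\bar a_j\in\ker L(\bar E,\bar\xi_j)$ the following holds with some $\epsilon>0$. If $(E,\xi_j,\tau_j,a_j,d\psi)$ differs from $(\bar E,\bar\xi_j,\bar\tau_j,\bar a_j,dt)$ by at most $\epsilon$ on a closed ball $B\subset\R^d\times(0,T)$, then
\[\|F\|_1\le C\sum_{j=1}^m\big(\|\mathcal R_j\|_1+\|\mathcal T_j\|_0+\|\phi_j\|_1+\|\alpha_j\|_0\big)\]
for all $\sigma\ge\sigma_*$ and all smooth $F,\phi_j,\alpha_j$ supported in the concentric ball $\frac12B$. The constants $C$ and $\sigma_*$ are uniform for coefficients in bounded subsets of $C^\infty(B)$.
\end{prop}

\begin{proof}
To a point $(\eta,\sigma)\in\R^{d+1}\times[0,\infty)$ of the unit half-sphere we associate $\zeta=\eta+i\sigma\,dt$. Definition \ref{nondegenerate} provides finitely many covectors for which \eqref{symbol} is injective. Injectivity persists for nearby $\zeta$ and does not depend on the normalization of the kernel vectors. By compactness, there are $\bar\xi_1,\dots,\bar\xi_m\in\cU$, a finite smooth partition of unity $\{\Theta_k\}$ on the half-sphere, and index sets $J_k$ such that \eqref{symbol}, restricted to $j\in J_k$, is injective on $\supp\Theta_k$. We extend $\Theta_k$ homogeneously of degree zero and regard it as a Fourier multiplier in $y$ with parameter $\sigma$.

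Put $\Lambda:=(|\eta|^2+\sigma^2)^{1/2}$ and $|v|_l:=\|\Lambda^l\hat v\|_{L^2}$. For $v$ supported in $B$, the norms $|e^{\sigma\psi}v|_l$ and $\|v\|_l$ are equivalent, uniformly in $\sigma$. Fix $k$. For a tuple $Z=(F,(\phi_j,\alpha_j)_{j\in J_k})$, set
\[\mathcal N_l(Z):=|F|_l+\sum_{j\in J_k}\big(|\phi_j|_{l+1}+|\alpha_j|_l\big),\quad l=0,1.\]
Let $\mathcal A$ be the operator $(\mathcal R_j,\mathcal T_j)_{j\in J_k}$ with $\partial_y$ replaced by $\partial_y-\sigma d\psi$. We measure its values by $|\mathcal AZ|:=\sum_j(|\mathcal R_j|_1+|\mathcal T_j|_0)$. Outside $\frac12B$ we interpolate all coefficients, including the covector field $d\psi$, to their constant values, so that they are $\epsilon$-close to those values everywhere and constant outside $B$. Let $\mathcal A_0$ be the operator with the constant coefficients.

For $\mathcal A_0$, the quantities $\Lambda\hat{\mathcal R}_j$ and $-i\hat{\mathcal T}_j$ are the left-hand sides of \eqref{symbol} at $\zeta/\Lambda$, evaluated on $(\Lambda\hat F,i\Lambda^2\hat\phi_j,\Lambda\hat\alpha_j)$. Plancherel's theorem therefore gives
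\[\mathcal N_1(\Theta_kZ)\le C_0|\mathcal A_0\Theta_kZ|.\]
By Leibniz's rule,
\[|(\mathcal A-\mathcal A_0)\Theta_kZ|\le C_1\epsilon\,\mathcal N_1(\Theta_kZ)+C\mathcal N_0(Z),\]
where $C_0$ and $C_1$ depend only on the constant coefficients. For $c\in C_c^\infty$, the mean value theorem and Young's inequality on the Fourier side give $|[\Theta_k,c]v|_l\le C|v|_{l-1}$. Hence $|[\mathcal A,\Theta_k]Z|\le C\mathcal N_0(Z)$. If $C_0C_1\epsilon\le\frac12$, we conclude that
\[\mathcal N_1(\Theta_kZ)\le C|\mathcal AZ|+C\mathcal N_0(Z).\]
Apply this to $e^{\sigma\psi}Z$, keep the component $F$ on the left, and sum over $k$. The term $\|F\|_0\le\sigma^{-1}\|F\|_1$ is absorbed for large $\sigma$.
\end{proof}

\subsection{The direct problem}
The next two lemmas are proved in the Appendix. The first describes the first arrival of a step wave.

\begin{lem}\label{arrival}
Let $E$ satisfy \eqref{simple}. For each $\omega\in\cO$ there is a continuous function $\varphi_\omega$ on $\R^d\times[0,T]$ such that $U_\omega(y,s)=0$ for $s>\varphi_\omega(y)$. For each $y_0\in\R^d\times(0,T)$ there is an open set $\cO(y_0)$ of full measure in $\cO$ with the following properties.
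\begin{itemize}
\item[(i)] For $\omega\in\cO(y_0)$, the function $\varphi_\omega$ is smooth and $d\varphi_\omega(y)\in\Sigma(E(y))$ near $y_0$. The map $\cO(y_0)\ni\omega\mapsto d\varphi_\omega(y_0)\in\Sigma(E(y_0))$ is open.
\item[(ii)] For $\omega\in\cO(y_0)$, near $(y_0,\varphi_\omega(y_0))$ we have
\begin{equation}\label{front}U_\omega(y,s)=W(y,s)\one_{\{s<\varphi_\omega(y)\}},\qquad W\in C^\infty,\quad W(y,\varphi_\omega(y))\ne0.\end{equation}
\end{itemize}
If $E_*\in D(K,M)$ is caustic-free in the direction $\omega$, then so is every $E\in D(K,M)$ sufficiently close to $E_*$ in $L^\infty$. For these $E$, the function $\varphi_\omega$ is smooth, $d\varphi_\omega\in\Sigma(E)$, and \eqref{front} holds for all $y\in\R^d\times[0,T]$ and $s\in\R$. All derivatives of $\varphi_\omega$ and $W$ are bounded on compact sets uniformly in $E$. Finally, $d\varphi_\omega(y)$ and $W(y,\varphi_\omega(y))$ depend continuously on $E$, uniformly in $y$.
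\end{lem}

\begin{lem}\label{final}
If $\theta\in C_c^\infty(\R)$ and $v=u_1^{\omega,\theta}-u_2^{\omega,\theta}$ satisfies \eqref{flux}, then $v(\cdot,T)=0$.
\end{lem}

\section{Proofs of main results}\label{Proof}
We first derive the equations used for both Theorem \ref{uniqueness} and Theorem \ref{stability}. Fix a direction, which we omit from the notation, and work in a region where \eqref{front} holds for both media. Write $L_i(\xi):=L(E_i(y),\xi)$ and
\[a_i(y):=W_i(y,\varphi_i(y)),\qquad b_i(y):=\partial_sW_i(y,\varphi_i(y)).\]
The equation $P_iU_i=0$ says that $P_iW_i=0$ for $s\le\varphi_i$ and that $L_i(d\varphi_i)a_i=0$. Together with the chain rule, this gives
\begin{equation}\label{jump}L_i(d\varphi_i)a_i=0,\qquad P_ia_i=L_i(d\varphi_i)b_i.\end{equation}
Set
\[F:=E_1-E_2,\quad\phi:=\varphi_1-\varphi_2,\quad\alpha:=a_1-a_2,\quad\beta:=b_1-b_2.\]
In \eqref{operators} take the coefficients $(E,\xi,\tau,a)=(E_1,d\varphi_1,\partial_t\varphi_2,a_2)$. Subtracting the relations \eqref{jump} for $i=1,2$, we find
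\begin{equation}\label{RT}\mathcal R=0,\qquad|\mathcal T|\le C\big(|F|+|d\phi|+|\alpha|+|\beta|\big).\end{equation}
Next, $\partial_t\varphi_i=H(E_i,\nabla\varphi_i)$. Wherever the segment between $(E_1,\nabla\varphi_1)$ and $(E_2,\nabla\varphi_2)$ consists of simple pairs, integration along this segment gives
\begin{equation}\label{phase}\partial_t\phi+V(y)\cdot\nabla\phi=\tr\big(V'(y)F\big)\end{equation}
with a smooth vector field $V$ and a smooth matrix $V'$.

Finally, we align the two fronts by setting
\[\widetilde W(y,s):=W_2(y,s-\phi(y)),\qquad w:=W_1-\widetilde W\qquad\text{for }s\le\varphi_1(y).\]
Then $P_1w=-\partial_t(F\widetilde W)+L_2(d\phi)\partial_s\widetilde W$. Since $P_1$, $F$, and $\phi$ do not depend on $s$,
\begin{equation}\label{behind}|P_1\partial_s^kw|\le C\big(|F|+|\partial_tF|+|d\phi|\big),\quad k=0,1,2.\end{equation}
At $s=\varphi_1(y)$ we have $w=\alpha$ and $\partial_sw=\beta$. If $s_*$ is a constant such that $\varphi_1-s_*$ has a positive lower bound, the one-dimensional trace inequality yields
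\begin{equation}\label{trace}|\alpha(y)|^2+|\beta(y)|^2\le C\sum_{k=0}^2\int_{s_*}^{\varphi_1(y)}|\partial_s^kw(y,s)|^2ds.\end{equation}

\subsection{Proof of Theorem \ref{uniqueness}}
\begin{proof}
Suppose that $F\not\equiv0$. Choose $y_0=(x_0,t_0)$ in the compact set $\supp F\subset Q$ with $t_0$ maximal, so that $E_1=E_2$ for $t\ge t_0$. By Lemma \ref{final} and uniqueness for the Cauchy problem, $u_1^{\omega,\theta}=u_2^{\omega,\theta}$ for $t\ge t_0$. Since
\[u^{\omega,\theta}=\int_\R U_\omega(\cdot,s)\theta'(s)\,ds,\]
the difference $U_{1,\omega}-U_{2,\omega}$ is independent of $s$ for $t_0\le t\le T$. It vanishes for large $s$, locally in $y$. Hence $U_{1,\omega}=U_{2,\omega}$ for $t_0\le t\le T$.

The set $\cO':=\cO_1(y_0)\cap\cO_2(y_0)$ is nonempty and open. Let $\omega\in\cO'$. By Lemma \ref{arrival}, for $y$ near $y_0$ the wave $U_{i,\omega}(y,s)$ vanishes for $s>\varphi_i(y)$ and is nonzero for $s$ slightly below $\varphi_i(y)$. Thus $\varphi_1=\varphi_2$ in $\{t\ge t_0\}$ near $y_0$, and consequently
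\begin{equation}\label{future}F,\ \phi,\ w,\ \alpha,\ \beta\quad\text{vanish in }\{t\ge t_0\}\text{ near }y_0.\end{equation}
In particular $E_1=E_2$, $d\varphi_1=d\varphi_2$, and $a_1=a_2\ne0$ at $y_0$.

Apply Proposition \ref{elliptic} with $\bar E=E_1(y_0)$ and $\cU=\{d\varphi_{1,\omega}(y_0)\mid\omega\in\cO'\}$. This selects directions $\omega_1,\dots,\omega_m\in\cO'$, and we take for $\bar a_j$ the corresponding amplitudes at $y_0$. From now on a subscript $j$ refers to $\omega_j$. Put $s_j:=\varphi_{1,\omega_j}(y_0)$ and
\[\psi(y):=t-t_0-|y-y_0|^2.\]
Choose $\delta>0$ and then $r>0$ so small that, on the closed ball $B$ with center $y_0$ and radius $4r$, the following hold for all $i$ and $j$:
\begin{itemize}
\item \eqref{front} is valid for $|s-s_j|\le2\delta$, and $|\varphi_{i,\omega_j}-s_j|<\delta/2$;
\item \eqref{phase} and \eqref{future} are valid, $L_1(d\psi)>0$, and $\partial_t\psi+V_j\cdot\nabla\psi>0$;
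\item the hypothesis of Proposition \ref{elliptic} is satisfied.
\end{itemize}
This is possible because $d\psi(y_0)=dt$.

Let $\chi\in C_c^\infty(\frac12B)$ equal $1$ for $|y-y_0|\le r$. By \eqref{future}, all terms below that contain a derivative of $\chi$ are supported in $\{\psi\le-r^2\}$. Their norms are therefore at most $C\mathcal E$, where $\mathcal E:=\sigma e^{-\sigma r^2}$.

From \eqref{scalar} and \eqref{phase} we obtain
\begin{equation}\label{est1}\sigma\|\chi\phi_j\|_1\le C\|\chi F\|_1+C\mathcal E.\end{equation}
For $|s-s_j|<\delta$ and $k=0,1,2$, apply Proposition \ref{Carleman} with $P=P_1$ and $\varphi=\varphi_{1,\omega_j}$ to $\chi\partial_s^kw_j(\cdot,s)$. Use \eqref{behind} and integrate in $s$. By \eqref{trace} with $s_*=s_j-\delta$,
\begin{equation}\label{est2}\sigma\big(\|\chi\alpha_j\|_0+\|\chi\beta_j\|_0\big)\le C\big(\|\chi F\|_1+\|\chi\phi_j\|_1+\mathcal E\big).\end{equation}
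On the other hand, Proposition \ref{elliptic} applied to $(\chi F,\chi\phi_j,\chi\alpha_j)$, together with \eqref{RT}, gives
\begin{equation}\label{est3}\|\chi F\|_1\le C\|\chi F\|_0+C\sum_{j=1}^m\big(\|\chi\phi_j\|_1+\|\chi\alpha_j\|_0+\|\chi\beta_j\|_0\big)+C\mathcal E.\end{equation}
Inserting \eqref{est1} and \eqref{est2} in \eqref{est3}, we get $\|\chi F\|_1\le C\sigma^{-1}\|\chi F\|_1+C\mathcal E$. Hence
\[\|e^{\sigma\psi}\chi F\|_{L^2}\le Ce^{-\sigma r^2}\]
for all large $\sigma$. It follows that $\chi F=0$ in $\{\psi>-r^2\}$. So $F$ vanishes near $y_0$, which contradicts $y_0\in\supp F$.
\end{proof}

\subsection{Proof of Theorem \ref{stability}}
\begin{proof}
We take $\psi=t$. For each $y_0\in K$, apply Proposition \ref{elliptic} to $E_*(y_0)$ and to the open set of covectors given by Lemma \ref{arrival}(i) for $E_*$. We obtain finitely many directions, and a ball $B\subset Q$ centered at $y_0$ on which the coefficients belonging to $E_*$ satisfy the closeness hypothesis strictly. Finitely many of the open balls $\frac12B$ cover $K$. Let $\omega_1,\dots,\omega_m$ be all the directions attached to them.

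Let $\epsilon$ be small. By the last part of Lemma \ref{arrival}, the closeness hypothesis then holds for the coefficients built from $E_1$ and $E_2$. Moreover, \eqref{RT}--\eqref{trace} hold on $\R^d\times[0,T]$, for $s$ in bounded intervals, with uniform constants. By finite speed of propagation, $F$, $\phi_j$, $w_j$, $\alpha_j$, and $\beta_j$ vanish for $y$ outside a fixed compact set $K'\subset\R^d\times[0,T]$. Fix $s_*$ and $\ell$ such that $s_*+1\le\varphi_{1,\omega_j}\le s_*+\ell$ on $K'$ for all $j$ and all $E_1$ under consideration.

Let $\mathcal D$ denote the sum on the right-hand side of the asserted inequality. At $t=T$ we have $\partial_t\phi_j=-V_j\cdot\nabla\phi_j$ and
\[w_j\big(x,T,\varphi_{1,\omega_j}(x,T)-r\big)=(Y_{1,\omega_j}-Y_{2,\omega_j})(x,r).\]
The derivation of \eqref{est1} and \eqref{est2}, now without a cutoff, therefore gives
\[\sigma\big(\|\phi_j\|_1+\|\alpha_j\|_0+\|\beta_j\|_0\big)\le C\|F\|_1+Ce^{C\sigma}\mathcal D.\]
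Apply Proposition \ref{elliptic} with a partition of unity on $K$. A cutoff $\chi$ contributes the term $\phi_jL_1(d\chi)a_{2,j}$ to $\mathcal R_j$, and a term bounded by $C(|F|+|\alpha_j|)$ to $\mathcal T_j$. Thus \eqref{RT} gives
\[\|F\|_1\le C\|F\|_0+C\sum_{j=1}^m\big(\|\phi_j\|_1+\|\alpha_j\|_0+\|\beta_j\|_0\big)\le\frac C\sigma\|F\|_1+Ce^{C\sigma}\mathcal D.\]
Fixing a large $\sigma$ proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{elasticity}}
We use the following elementary fact here and in the next subsection.

\begin{lem}\label{divisible}
Let $\Delta\in\R[\xi',\tau]$ be irreducible and of positive degree in $\tau$, and suppose that it vanishes on $\Sigma(E)$. Then $\Delta$ divides every complex polynomial that vanishes on a nonempty open subset of $\Sigma(E)$.
\end{lem}
\begin{proof}
Taking real and imaginary parts, we may assume that the polynomial is real. If it is not divisible by $\Delta$, then the resultant of the two with respect to $\tau$ is a nonzero polynomial in $\xi'$. But this resultant vanishes on an open set, since $\Sigma(E)$ is a graph over an open set of $\xi'$.
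\end{proof}

\begin{proof}[Proof of Theorem \ref{elasticity}]
Write $p\odot q:=\frac12(p\otimes q+q\otimes p)$ and $\mathcal M(\xi):=\rho\tau^2I-\Gamma(\xi')$. For \eqref{elastic},
\[L(E,\xi)(v,S)=\big(\tau\rho v-S\xi',\ \tau\sC^{-1}S-\xi'\odot v\big).\]
On $\Sigma(E)$ we have $\tau>0$, and $\rho\tau^2$ is the largest eigenvalue of $\Gamma(\xi')$. The kernel of $L(E,\xi)$ is spanned by $a=(\tau p,S_0)$, where $p$ spans $\ker\mathcal M(\xi)$ and $S_0:=\sC(\xi'\odot p)$. We claim:
\begin{equation}\label{claim}\begin{gathered}\text{a polynomial vector }q(\xi)\text{ of degree at most one in }\tau\text{ is zero}\\ \text{if }q(\xi)\cdot p=0\text{ on a nonempty open subset of }\Sigma(E).\end{gathered}\end{equation}
Indeed, on $\Sigma(E)$ the adjugate $\adj\mathcal M$ is a multiple of $p\otimes p$. By \eqref{irreducible} and Lemma \ref{divisible}, the entries of $(\adj\mathcal M)q$ are divisible by $\det\mathcal M$. Their degree in $\tau$ is at most $2d-1$, so they vanish identically. Hence $q=0$.

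Fix $\cU$ and $\zeta$ as in Definition \ref{nondegenerate}. Consider \eqref{symbol} for one covector $\xi\in\cU$, with $F=\diag(0,G)$ and $\alpha=(v,S)$. In terms of
\[e:=\sC^{-1}S+GS_0,\qquad\kappa:=\zeta_0\xi'-\tau\zeta',\]
the equations are
\begin{align}\label{el1}S\xi'&=\tau\rho v+\lambda(\rho\tau\zeta_0p-S_0\zeta'),&S\zeta'&=\zeta_0\rho v,\\
\label{el2}\tau e&=\xi'\odot v-\lambda\,\kappa\odot p,&\zeta_0e&=\zeta'\odot v.\end{align}
The vector $\kappa$ vanishes only if $\xi$ is parallel to $\zeta$, so we may shrink $\cU$ to have $\kappa\ne0$. Eliminating $e$ from \eqref{el2} gives $\kappa\odot(v-\lambda\zeta_0p)=0$, that is, $v=\lambda\zeta_0p$. Since $S$ is symmetric, $\zeta'\cdot S\xi'=\xi'\cdot S\zeta'$. By \eqref{el1}, this means
\[\lambda\,q(\xi)\cdot p=0,\qquad q(\xi):=2\rho\tau\zeta_0\zeta'-\big(\sC(\zeta'\odot\zeta')+\rho\zeta_0^2I\big)\xi'.\]
The polynomial $q$ is not zero. Otherwise $\zeta_0\zeta'=0$ and $\sC(\zeta'\odot\zeta')=-\rho\zeta_0^2I$, which forces $\zeta=0$. By \eqref{claim}, we may shrink $\cU$ again so that $q(\xi)\cdot p\ne0$ on it. For $\xi\in\cU$ we then obtain successively $\lambda=0$, $v=0$, $e=0$, and $S\xi'=0$. Hence
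\begin{equation}\label{el3}S=-\widetilde\sC(\xi'\odot p),\qquad\widetilde\Gamma(\xi')p=0,\end{equation}
where $\widetilde\sC:=\sC G\sC$ and $\widetilde\Gamma$ is its Christoffel matrix.

If $\widetilde\Gamma(\xi')p=0$ for all $\xi\in\cU$, then $\widetilde\Gamma=0$ by \eqref{claim}. In that case $\widetilde\sC_{ijkl}$ is antisymmetric in $(j,l)$ and symmetric in $(k,l)$, so $\widetilde\sC=0$ and $G=0$. Since $G$ ranges over a finite-dimensional space, finitely many $\xi_j\in\cU$ already force $G=0$. Then $S=0$ for each of them by \eqref{el3}. This proves nondegeneracy.

Finally, \eqref{qP} implies \eqref{simple} for every $\cO$. Since $(v,S)\cdot A(\nu)(v,S)=-2v\cdot S\nu$, equality of the velocities on the boundary implies \eqref{flux}. Theorem \ref{uniqueness} gives $\sC_1=\sC_2$.
\end{proof}

\subsection{Proof of Theorem \ref{Maxwell}}
\begin{proof}
Let $\varepsilon$ have distinct eigenvalues $\mu_1,\mu_2,\mu_3$ and orthonormal eigenvectors $n_1,n_2,n_3$. We have
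\[L(E,\xi)(e,h)=(\tau\varepsilon e-\xi'\times h,\ \tau h+\xi'\times e).\]
On $\Sigma(E)$, we have $\tau>0$, and the component $e$ of the kernel vector $a=(e,h)$ spans the kernel of $\mathcal M(\xi):=\tau^2\varepsilon-|\xi'|^2I+\xi'\otimes\xi'$. Moreover $\det\mathcal M=\tau^2\Delta$, where the Fresnel quartic $\Delta$ is even in $\tau$ and $\Delta(\xi',0)=|\xi'|^2\,\xi'\cdot\varepsilon\xi'$. The roots of $\Delta(n_k,\cdot)$ are given by $\tau^2=1/\mu_i$, $i\ne k$.

We recall why $\Delta$ is irreducible. As in Remark \ref{ellipsoid}, a factorization would consist of two quadratics. At $\tau=0$ these would be multiples of the non-proportional forms $|\xi'|^2$ and $\xi'\cdot\varepsilon\xi'$, and the evenness of $\Delta$ would force both to be even in $\tau$. One factor would then be a multiple of $\tau^2-c|\xi'|^2$. This is impossible, because the three axes have no common root.

Suppose that a polynomial vector $q(\xi')$ satisfies $q(\xi')\cdot e=0$ on a nonempty open subset of $\Sigma(E)$. By Lemma \ref{divisible}, $(\adj\mathcal M)q$ vanishes wherever $\Delta$ does. At $\xi=(n_k,\mu_i^{-1/2})$ with $i\ne k$, the adjugate is a nonzero multiple of $n_i\otimes n_i$. Hence
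\begin{equation}\label{axes}q(n_k)\cdot n_i=0\quad\text{for all }i\ne k.\end{equation}

Fix $\cU$ and $\zeta$, and put $\kappa:=\zeta_0\xi'-\tau\zeta'$. Since $\kappa\cdot\kappa$ is a nonzero quadratic polynomial in $\xi$, Lemma \ref{divisible} lets us shrink $\cU$ so that $\kappa\cdot\kappa\ne0$ on it. If $\zeta'\ne0$, then $q=\xi'\times\zeta'$ violates \eqref{axes}, so we can also arrange $\det(e,\xi',\zeta')\ne0$ on $\cU$.

Consider \eqref{symbol} for one $\xi\in\cU$, scaled so that $\tau=1$. With $F=\diag(G,0)$, $\alpha=(\tilde e,\tilde h)$, and $D:=\varepsilon\tilde e+Ge$, it reads
\begin{align}\label{em1}D&=\xi'\times\tilde h-\lambda\,\kappa\times h,&\zeta_0D&=\zeta'\times\tilde h,\\
\label{em2}\tilde h&=-\xi'\times\tilde e+\lambda\,\kappa\times e,&\zeta_0\tilde h&=-\zeta'\times\tilde e.\end{align}
Eliminating the left-hand sides gives $\tilde h=\lambda\zeta_0h+c'\kappa$ and $\tilde e=\lambda\zeta_0e+c\kappa$ with scalars $c,c'$. As $h=-\xi'\times e$, the first equation of \eqref{em2} becomes $c'\kappa=\kappa\times(\lambda e+c\xi')$. Taking the product with $\kappa$ shows that
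\[c'=0,\qquad\kappa\times(\lambda e+c\xi')=0.\]
If $\zeta'\ne0$, then $e,\xi',\kappa$ are independent, so $\lambda=c=0$. If $\zeta'=0$, then $\kappa=\zeta_0\xi'$, and $\lambda=0$ because $h\ne0$. In both cases $\lambda=0$, $\tilde h=0$, $D=0$, and $\tilde e$ is a multiple of $\xi'$. Therefore
\[\tilde e=-\varepsilon^{-1}Ge,\qquad\xi'\times\varepsilon^{-1}Ge=0.\]
If the last identity holds on all of $\cU$, then \eqref{axes} shows that $\varepsilon^{-1}Gn_i$ is a multiple of both $n_k$ with $k\ne i$, so $G=0$. As before, finitely many $\xi_j\in\cU$ already force $G=0$, and then $\tilde e=0$ for each of them. This proves nondegeneracy.

Since $(e,h)\cdot A(\nu)(e,h)=2h\cdot(\nu\times e)$, the uniqueness follows from Theorem \ref{uniqueness}.
\end{proof}

\section{Appendix}
\subsection{Proof of Lemma \ref{arrival}}
\begin{proof}
\emph{Step 1: the domain of influence.} Let $\mathcal K$ be the set of real symmetric positive semidefinite $N\times N$ matrices of trace one. We call \emph{causal curves} the solutions of
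\[\dot x=f(x,t,\mu(t)),\qquad f_j(y,\mu):=\frac{\tr(A^j\mu)}{\tr(E(y)\mu)},\]
with measurable controls $\mu(t)\in\mathcal K$. Let $\Phi^\mu(t';x,t)$ be the position at time $t'$ of the curve through $(x,t)$. These maps are Lipschitz in $(x,t)$ and have bounded second derivatives in $x$, uniformly in $\mu$. The sets $f(y,\mathcal K)$ are compact and convex, and
\begin{equation}\label{support}\max_{\mu\in\mathcal K}\big(-\xi'\cdot f(y,\mu)\big)=H(E(y),\xi').\end{equation}
By Filippov's theorem on control systems with compact convex velocity sets (see \cite[Chapter 7]{CS}), the attainable set $J(y):=\{\Phi^\mu(0;y)\mid\mu\}$ is compact.

For a Lipschitz function $g$ on $\R^d$, put $\varphi^g(y):=\max_{J(y)}g$. This function is Lipschitz, equals $g$ at $t=0$, and is nondecreasing along causal curves. Hence $L(E,d\varphi^g)\ge0$ almost everywhere. Use \eqref{identity} with $\sigma=0$, $\varphi=\varphi^g$, and a bounded nonincreasing $n\ge0$ that is positive exactly on $(-\infty,s)$. Gronwall's inequality gives
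\begin{equation}\label{speed}Pu=0,\quad u(\cdot,0)=0\text{ in }\{g<s\}\quad\Longrightarrow\quad u=0\text{ in }\{\varphi^g<s\}.\end{equation}
Here the energy inequality passes from smooth solutions to $L^2$ solutions by density, and \eqref{speed} extends to $L^2_{\rm loc}$ solutions by finite speed of propagation. We define
\[\varphi_\omega(y):=\max_{z\in J(y)}\omega\cdot z.\]
This function is jointly continuous in $(y,\omega)$, and \eqref{speed} gives the first assertion.

\emph{Step 2: smoothness near $y_0$.} Let $x(\cdot)$ be a causal curve ending at $y$, with control $\mu$, whose initial point $z$ attains this maximum. Let $\pi$ solve $\dot\pi=-(\partial_xf)^T\pi$, $\pi(0)=\omega$. Pontryagin's maximum principle \cite[Chapter 7]{CS} states that, for almost every $t$, the control $\mu(t)$ attains the maximum in \eqref{support} with $\xi'=\pi(t)$. Thus the nonnegative function $H+\xi'\cdot f(\cdot,\mu(t))$ vanishes at $(x(t),\pi(t))$. At a simple pair its derivatives vanish too, and this is \eqref{ray}. By \eqref{simple} and continuation from $t=0$, $(x,\pi)$ is the ray starting from $(z,\omega)$. Conversely, every ray is causal, with control $a\otimes a$ for a unit kernel vector $a$, and for this control $\pi=\Xi$.

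Write $y_0=(x_0,t_0)$. Let $\cO(y_0)$ be the set of $\omega\in\cO$ for which the maximum over $J(y_0)$ is attained at a single point $z_0$, and $\partial_zX(t_0;z_0,\omega)$ is invertible. The first condition holds wherever the convex function $\omega\mapsto\varphi_\omega(y_0)$ is differentiable, hence almost everywhere. For the second, let $\mathcal G(\eta)$ be the covector at time $0$ of the ray passing through $(x_0,\eta)$ at time $t_0$. The map $\mathcal G$ is smooth on an open subset of $\R^d$. Along a ray through $y_0$, each of $\partial_zX(t_0)$ and $d\mathcal G$ is singular exactly when the linearization of \eqref{ray} has a nonzero solution with $\delta\Xi(0)=0$ and $\delta X(t_0)=0$. By Sard's theorem, $\cO(y_0)$ has full measure.

Let $\omega_0\in\cO(y_0)$. For $(y,\omega)$ near $(y_0,\omega_0)$, every maximizer $z$ solves $X(t;z,\omega)=x$. It is also close to $z_0$, since limits of maximizers are maximizers. By the implicit function theorem it is a unique smooth function $z(y,\omega)$. So $\cO(y_0)$ is open, and $\varphi_\omega(y)=\omega\cdot z(y,\omega)$ is smooth. The homogeneity of $H$ gives $\frac d{dt}\big((\partial_zX)^T\Xi\big)=0$, whence
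\begin{equation}\label{eikonal}\nabla\varphi_\omega=\Xi,\qquad\partial_t\varphi_\omega=-\Xi\cdot\dot X=H(E,\nabla\varphi_\omega).\end{equation}
The map $\omega\mapsto\nabla\varphi_\omega(y_0)$ is a local inverse of $\mathcal G$. This proves (i).

\emph{Step 3: no earlier focal point.} We use the argument familiar from Mather's graph theorem. Fix $\omega\in\cO(y_0)$ and $t\in[0,t_0]$, and write $(x_z,\xi_z):=(X,\Xi)(t;z,\omega)$. For $z$ near $z_0$, the ray from $z$ is maximizing at time $t_0$. By monotonicity, $\varphi_\omega=\omega\cdot z$ along it on $[0,t_0]$. If $\mu$ is its control, then
\[\omega\cdot\Phi^\mu(0;x,t)\le\varphi_\omega(x,t)\le\varphi_\omega\big(\Phi^\mu(t_0;x,t),t_0\big),\]
with equality at $x=x_z$. The outer functions have uniformly bounded second derivatives in a fixed neighborhood of $x_{z_0}$, and the left one has gradient $\xi_z$ at $x_z$. Therefore
\[|\varphi_\omega(x,t)-\omega\cdot z-\xi_z\cdot(x-x_z)|\le C|x-x_z|^2\]
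in that neighborhood. Comparing these inequalities for $z$ and $z'$ on small balls centered at $x_z$ of radius at least $|x_z-x_{z'}|$, we get $|\xi_z-\xi_{z'}|\le C|x_z-x_{z'}|$. So a vector annihilated by $\partial_zX(t;z_0,\omega)$ is annihilated by $\partial_z\Xi(t;z_0,\omega)$ as well. It is then zero, because the flow of \eqref{ray} is a local diffeomorphism.

Consequently, for small $r>0$, the map $(z,t)\mapsto(X(t;z,\omega),t)$ is a diffeomorphism from $\{|z-z_0|<r\}\times[0,t_0+r]$ onto a tube. In this tube $\varphi_\omega=\omega\cdot z$ is smooth and satisfies \eqref{eikonal}.

\emph{Step 4: the wave near the front.} We use the progressing wave expansion of Lax \cite{La}. Write $\varphi=\varphi_\omega$. In the tube, solve
\[L(E,d\varphi)c_0=0,\qquad L(E,d\varphi)c_{k+1}=-Pc_k\quad(k\ge0).\]
The kernel of $L(E,d\varphi)$ is spanned by a smooth unit vector $a$. The component of $c_{k+1}$ orthogonal to $a$ is determined algebraically. The solvability condition $a\cdot Pc_k=0$ is a linear ordinary differential equation for $a\cdot c_k$ along the rays. At $t=0$ we prescribe $c_0=\chi_0a_\omega$ and $a\cdot c_k=0$ for $k\ge1$, where $\chi_0\in C_c^\infty(\{|z-z_0|<r\})$ equals $1$ on an open neighborhood $O$ of $z_0$. Then all $c_k$ are supported in a smaller tube, and $c_0(y_0)\ne0$. Since $E=E_0$ near $t=0$, we also have $c_k=0$ on $O\times\{0\}$ for $k\ge1$.

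By Borel's lemma, there is a smooth $W_0(y,s)$, supported in the smaller tube, with Taylor series $\sum_kc_k(\varphi-s)^k/k!$ at $s=\varphi$ and equal to $a_\omega$ for $y\in O\times\{0\}$. For $U^0:=W_0\one_{\{s<\varphi\}}$, the function $PU^0$ is smooth in $(y,s)$. Hence the solution $U^1$ of $PU^1=-PU^0$ with zero initial value is smooth in $(y,s)$ too.

The remainder $U^2:=U_\omega-U^0-U^1$ solves $PU^2=0$, and its initial value vanishes on $O\cup\{\omega\cdot x<s\}$. Choose $0\le\vartheta\in C_c^\infty(O)$ with $\vartheta(z_0)>0$, and put $g(z):=\omega\cdot z-\vartheta(z)$. This initial value then vanishes on $\{g<s\}$. Since $z_0$ is the only maximizer, $\varphi^g(y_0)<\varphi(y_0)$. By \eqref{speed}, $U^2=0$ near $(y_0,\varphi(y_0))$. There $U^1=U_\omega=0$ for $s>\varphi$, so \eqref{front} holds with $W=W_0+U^1$ and $W(y,\varphi(y))=c_0(y)$. This proves (ii).

\emph{Step 5: caustic-free media.} On $D(K,M)$, closeness in $L^\infty$ implies closeness in every $C^k$ by interpolation. Only rays starting in a fixed compact set meet $K$. Hence being caustic-free in the direction $\omega$ is an open condition. For a caustic-free medium, $X(t;\cdot,\omega)$ is a local diffeomorphism of $\R^d$ that equals a translation outside a compact set, so it is a diffeomorphism. Thus $\varphi_\omega$ is smooth everywhere, and Step 4 applies with $\chi_0=1$ and $U^2=0$. The construction involves only ordinary differential equations, Borel's lemma, and $H^k$ energy estimates for $P$. Each of these is uniform on bounded subsets of $C^\infty$, which gives the stated bounds. The continuity of $d\varphi_\omega$ and $c_0$ in $E$ follows from their ordinary differential equations.
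\end{proof}

\subsection{Proof of Lemma \ref{final}}
\begin{proof}
The function $v$ is smooth, vanishes for $t\le0$, and has compact support in $x$, locally uniformly in $t$. Outside $\Omega$ it solves the system with coefficient $E_0$. By \eqref{flux}, its energy in $\R^d\setminus\Omega$ is constant, so $v=0$ there.

For $t\ge T$, the function $v$ solves the constant coefficient system on all of $\R^d$, with constant energy and with support in $\overline\Omega$. Hence its Fourier transform in $x$ and the gradient of this transform are bounded uniformly in $t\ge T$. With $\mathcal B:=E_0^{-1}A(\xi')$ we have
\[\hat v(r\xi',t)=e^{-ir(t-T)\mathcal B}\hat v(r\xi',T),\]
and the exponential is unitary for the inner product given by $E_0$. Differentiate at $r=1$ and let $t\to\infty$. This shows $\mathcal B\hat v(\xi',T)=0$, that is, $A(\nabla)v(\cdot,T)=0$.

On the other hand, integrating the two equations over $(0,T)$ and subtracting gives $E_0v(\cdot,T)=-A(\nabla)\int_0^Tv\,dt$. Integration by parts now yields
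\[\int_{\R^d}v(x,T)\cdot E_0v(x,T)\,dx=\int_{\R^d}A(\nabla)v(x,T)\cdot\Big(\int_0^Tv(x,t)\,dt\Big)dx=0.\qedhere\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFO} S. Alexakis, A. Feizmohammadi, and L. Oksanen. Lorentzian Calder\'on problem under curvature bounds. \emph{Invent. Math.}, 229, 2022.
\bibitem{BK} A. L. Bukhgeim and M. V. Klibanov. Global uniqueness of a class of multidimensional inverse problems. \emph{Soviet Math. Dokl.}, 24, 1981.
\bibitem{CFGY} P. Cannarsa, G. Floridia, F. G\"olgeleyen, and M. Yamamoto. Inverse coefficient problems for a transport equation by local Carleman estimate. \emph{Inverse Problems}, 35, 2019.
\bibitem{CFY} P. Cannarsa, G. Floridia, and M. Yamamoto. Carleman estimate with piecewise weight and applications to inverse problems for first-order transport equations. arXiv:2507.17675.
\bibitem{CS} P. Cannarsa and C. Sinestrari. \emph{Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control}. Birkh\"auser, 2004.
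\bibitem{CNO} C. I. C\^arstea, G. Nakamura, and L. Oksanen. Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain. \emph{Trans. Amer. Math. Soc.}, 373, 2020.
\bibitem{dHILV} M. V. de Hoop, J. Ilmavirta, M. Lassas, and A. V\'arilly-Alvarado. Reconstruction of generic anisotropic stiffness tensors from partial data around one polarization. arXiv:2307.03312.
\bibitem{dHUV} M. V. de Hoop, G. Uhlmann, and A. Vasy. Recovery of material parameters in transversely isotropic media. \emph{Arch. Ration. Mech. Anal.}, 235, 2020.
\bibitem{Es} G. Eskin. Inverse hyperbolic problems with time-dependent coefficients. \emph{Comm. Partial Differential Equations}, 32, 2007.
\bibitem{FO} S. Filippas and L. Oksanen. Stability for a formally determined Lorentzian inverse problem. arXiv:2610.10413.
\bibitem{FT} G. Floridia and H. Takase. Inverse problems for first-order hyperbolic equations with time-dependent coefficients. \emph{J. Differential Equations}, 305, 2021. arXiv:2009.12039.
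\bibitem{FTY} G. Floridia, H. Takase, and M. Yamamoto. A Carleman estimate and an energy method for a first-order symmetric hyperbolic system. \emph{Inverse Probl. Imaging}, 16, 2022.
\bibitem{GY} F. G\"olgeleyen and M. Yamamoto. Stability for some inverse problems for transport equations. \emph{SIAM J. Math. Anal.}, 48, 2016.
\bibitem{KRS} V. P. Krishnan, Rakesh, and S. Senapati. Stability for a formally determined inverse problem for a hyperbolic PDE with space and time dependent coefficients. \emph{SIAM J. Math. Anal.}, 53, 2021.
\bibitem{KLS} Y. Kurylev, M. Lassas, and E. Somersalo. Maxwell's equations with a polarization independent wave velocity: direct and inverse problems. \emph{J. Math. Pures Appl.}, 86, 2006.
\bibitem{LMOSZ} M. Lassas, S. Ma, L. Oksanen, M. Salo, and J. Zhai. Determination of an anisotropic perturbation in elastic inverse scattering. arXiv:2604.27390.
\bibitem{La} P. D. Lax. Asymptotic solutions of oscillatory initial value problems. \emph{Duke Math. J.}, 24, 1957.
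\bibitem{ORS} L. Oksanen, Rakesh, and M. Salo. Semiglobal uniqueness for the Lorentzian Calder\'on problem. arXiv:2608.13116.
\bibitem{Ra} L. Rachele. An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior. \emph{J. Differential Equations}, 162, 2000.
\bibitem{RS} Rakesh and M. Salo. The fixed angle scattering problem and wave equation inverse problems with two measurements. \emph{Inverse Problems}, 36, 2020.
\bibitem{St} P. Stefanov. Uniqueness of the multi-dimensional inverse scattering problem for time dependent potentials. \emph{Math. Z.}, 201, 1989.
\bibitem{SUV} P. Stefanov, G. Uhlmann, and A. Vasy. Local recovery of the compressional and shear speeds from the hyperbolic DN map. \emph{Inverse Problems}, 34, 2018.
\end{thebibliography}

\end{document}
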